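\documentclass[12pt]{article}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{result}[theorem]{Result}

\def\PG{{\rm PG}}
\def\K{\mathbb K}
\def\P{\mathbb P}
\def\fq{\mathbb F_q}
\def\fr{\mathbb F_r}
\def\cB{\mathcal B}
\def\cE{\mathcal E}
\def\cF{\mathcal F}
\def\cI{\mathcal I}
\def\cK{\mathcal K}
\def\cN{\mathcal N}
\def\cS{\mathcal S}
\def\cT{\mathcal T}
\def\cX{\mathcal X}
\def\cZ{\mathcal Z}

\title{Large Arcs of Projective Spaces of Odd Order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a large arc of $\PG(2,q)$, $q$ odd, by viewing it as a set of generators of a threefold. A component of Segre's envelope is embedded in this threefold much as a maximal curve is embedded in a Hermitian variety. We prove that every arc with at least $q+2-10^{-4}q^{2/3}$ points is contained in a conic or, if $q$ is a square, in a Kestenband arc. Hence the second largest complete arc has $q-\sqrt q+1$ points for every large odd square $q$, as has long been conjectured, and it is unique. It also follows that the MDS conjecture holds for odd $q$ in dimensions up to $10^{-4}q^{2/3}$. In a fixed characteristic, earlier results of this kind stop at the order of magnitude $\sqrt q$.
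\end{abstract}

\section{Introduction}
An arc of $\PG(n,q)$ is a set of points no $n+1$ of which lie in a hyperplane. It is complete if no larger arc contains it. Arcs have been a central topic in Finite geometry since the work of B.~Segre, not least because they are equivalent to linear MDS codes; for surveys see \cite{BLs,HS}. Let $q=p^h$ be odd. By a theorem of Segre, the largest arcs of $\PG(2,q)$ are the conics, with $q+1$ points. The size $m'(2,q)$ of the second largest complete arc is much harder to find. Its interest comes in part from the MDS conjecture, which for odd $q$ and $n<q$ asserts that an arc of $\PG(n,q)$ has at most $q+1$ points.

Segre \cite{Se} proved that $m'(2,q)\le q-\frac14\sqrt q+\frac74$. Voloch \cite{V1,V2} obtained the bound $\frac{44}{45}q+\frac89$ for prime $q$, and the bound $q-\frac14\sqrt{pq}+\frac{29}{16}p+1$ for non-square $q$. For square $q$, Hirschfeld and Korchm\'aros \cite{HK1,HK2} raised Segre's coefficient $\frac14$ to $\frac12$. Later, Ball and Lavrauw \cite{BL} showed that $m'(2,q)<q-\sqrt q+\sqrt q/p+3$. In the other direction, Kestenband \cite{Ke} found that two Hermitian curves may meet in an arc with $q-\sqrt q+1$ points, and these \emph{Kestenband arcs} are complete \cite{BS,FHT}. This has led to the conjecture that $m'(2,q)=q-\sqrt q+1$ for all odd squares $q>9$; see \cite{GPTU,HS}. As for the MDS conjecture, Ball \cite{Ba} proved it for $n<p$, and Ball and De Beule \cite{BDB} for $n<2p-2$. The planar bounds give it for $n$ up to about $\frac14\sqrt{pq}$ or $\sqrt q-\sqrt q/p$, according as $h$ is odd or even. For fixed $p$, none of the results known to us goes beyond the order of magnitude $\sqrt q$.

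Our method resembles the one that Korchm\'aros, Nagy and Speziali \cite{KNS} devised for constructing hemisystems. They control a set of generators of the Hermitian surface through a curve that is naturally embedded in it: the tangent planes of the surface hyperosculate the curve, and B\'ezout's theorem turns this fact into information about generators. Our argument runs in the reverse direction. An arc comes with a curve, namely a component of Segre's envelope, but with no ambient variety. We construct a threefold in $\P^2\times\P^2$ whose fibres play the role of the hyperosculating planes. The points of the arc then become generators of this threefold. There are so many of them that they must belong to a two-parameter family, and this family turns out to satisfy two Hermitian equations.

Several ingredients come from other sources. The hyperosculating conics of the envelope were introduced in \cite{V2,HK1,HK2}. The use of Castelnuovo's bound follows the theory of maximal curves \cite{FT}. A form in two sets of variables, different from ours, is attached to an arc in \cite{BL}.

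We prove the following two theorems.

\begin{theorem}\label{main}
Let $q$ be odd, and let $\cK$ be an arc of $\PG(2,q)$ with at least $q+2-10^{-4}q^{2/3}$ points. Then either $\cK$ is contained in a conic, or $q$ is a square and $\cK$ is contained in a Kestenband arc. In particular:
\begin{itemize}
\item[\rm(i)] if $q>10^{25}$ is a square, then $m'(2,q)=q-\sqrt q+1$, and the complete arc of this size is unique up to projectivities;
\item[\rm(ii)] if $q$ is not a square, then every complete arc other than a conic has fewer than $q+2-10^{-4}q^{2/3}$ points.
\end{itemize}
\end{theorem}

\begin{theorem}\label{mds}
Let $q$ be odd and $n\ge3$. Every arc of $\PG(n,q)$ with at least $q+n-10^{-4}q^{2/3}$ points is contained in a normal rational curve. In particular, for $n\le 10^{-4}q^{2/3}+1$ the MDS conjecture holds in $\PG(n,q)$, and the normal rational curves are the only arcs with $q+1$ points.
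\end{theorem}

The constants have not been optimised. The conjecture on $m'(2,q)$ is not decided here for the finitely many squares below $10^{25}$, and even $q$ is not considered. Part (ii) improves Voloch's bound for all but finitely many $q$ with odd $h\ge5$, whereas his bounds remain the better ones for $h=1,3$.

There are six further sections. Section \ref{back} recalls what we need about arcs and Hermitian curves, and Section \ref{env} studies the envelope. In Section \ref{gen} we state three conditions, (A), (B) and (C), on a threefold, and we show that together they force the arc into a Kestenband arc. A threefold satisfying (A) and (B) is constructed in Section \ref{AB}, and it is adjusted in Section \ref{CC} so that (C) holds as well. The theorems are deduced in Section \ref{final}.

\section{Background on arcs and Hermitian curves}\label{back}
Throughout, $q$ is a power of the odd prime $p$, and varieties are taken over the algebraic closure $\K$ of $\fq$. Points of the plane are denoted by $a,b,A,B$, and points of the dual plane by $P,X$. The lines through a point $B$ form the line $B^*=\{X\mid B\cdot X=0\}$ of the dual plane. Field automorphisms act on points, matrices and forms through their coordinates or coefficients. For a power $s$ of $p$, raising all these entries to the $s$-th power is indicated by the exponent $(s)$.

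If a plane arc $\cK$ has $q+2-t$ points, then $t\ge1$, and each point of $\cK$ lies on exactly $t$ \emph{tangents}, that is, lines which meet $\cK$ in no other point.

\begin{result}[Segre \cite{Se}; see {\cite[Chapter 10]{Hi}}]\label{segre}
Let $\cK$ be an arc of $\PG(2,q)$ with $q+2-t>(2q+4)/3$ points. There is a curve $\cE$ of degree $2t$ in the dual plane with the following properties. For each $a\in\cK$, the line $a^*$ meets $\cE$ exactly in the $t$ tangents at $a$, each with intersection multiplicity $2$. At least one irreducible component of $\cE$ has multiplicity one.
\end{result}

For $q=r^2$ we write $\bar y=y^r$ for $y\in\fq$. A \emph{Kestenband arc} is the set of common zeros in $\PG(2,q)$ of a two-dimensional $\fr$-space of Hermitian forms whose non-zero members are all non-degenerate.

\begin{result}[\cite{Ke,BS,FHT}]\label{kest}
For $q=r^2\ge9$, a Kestenband arc is a complete arc with $q-r+1$ points. It is an orbit of the subgroup of order $q-r+1$ of a Singer group, and any two Kestenband arcs are projectively equivalent.
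\end{result}

\begin{lemma}\label{ext}
Let $q\ge10^6$, and let $\cB$ be a conic or a Kestenband arc. An arc $\cK$ with at least $0.9q$ points in $\cB$ is contained in $\cB$.
\end{lemma}
\begin{proof}
Suppose that $b\in\cK\setminus\cB$. The line $b^*$ is not a component of the envelope of $\cB$, since otherwise all the lines $ab$ with $a\in\cB$ would be tangents and $\cB$ would not be complete. So $b$ lies on at most $2(\sqrt q+1)$ tangents of $\cB$, and hence on at least $\frac12(q-3\sqrt q-1)$ secants. Each of these secants contains a point of $\cB\setminus\cK$. But $|\cB\setminus\cK|\le0.1q+1$.
\end{proof}

\begin{lemma}\label{herm}
Let $q=r^2$, and let $\cK'$ be an arc with more than $2r+2$ points. Suppose that the pairs $(\bar a,a)$, $a\in\cK'$, are zeros of two linearly independent bilinear forms over $\K$, or of one such form of rank $2$. Then $\cK'$ is contained in a Kestenband arc.
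\end{lemma}
\begin{proof}
Let $\cN$ be the space of the matrices $N$ over $\fq$ with $\bar a^TNa=0$ for all $a\in\cK'$. The forms in the statement belong to $\cN\otimes\K$. As $\cN$ is invariant under $N\mapsto\bar N^T$, it has a basis of Hermitian matrices. A degenerate Hermitian curve consists of at most $r+1$ lines, so it cannot contain $\cK'$. Hence every non-zero Hermitian matrix in $\cN$ has rank $3$. Under either hypothesis it follows that $\dim\cN\ge2$, and two independent Hermitian matrices in $\cN$ define the required arc.
\end{proof}

\section{Envelopes and their hyperosculating conics}\label{env}
Let $\cX$ be a non-singular irreducible projective curve of genus $g$. The \emph{orders} of a linear series at a point are the multiplicities of that point in the divisors of the series. The orders at a general point are called the orders of the series. A full account of the following facts is given in \cite{HKT}.

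\begin{result}[\cite{SV,GV}]\label{sv}
Let $f_0,\dots,f_s$ be coordinate functions of a base-point-free linear series on $\cX$ of dimension $s$ and degree $\delta$, with orders $\epsilon_0<\dots<\epsilon_s$.
\begin{itemize}
\item[\rm(i)] At every point, the $i$-th order is at least $\epsilon_i$.
\item[\rm(ii)] If $\epsilon$ is an order and $p\nmid\binom{\epsilon}{i}$, then $i$ is an order.
\item[\rm(iii)] If the curve and the series are defined over $\fq$, then
$$s\,|\cX(\fq)|\le c\,(2g-2)+(q+s)\delta$$
for some integer $c$ with $0\le c\le\epsilon_0+\dots+\epsilon_s$.
\item[\rm(iv)] If $\epsilon_s=\nu$ is a power of $p$, then $\sum z_i^\nu f_i=0$ for some $z_i\in\K(\cX)$, not all zero.
\end{itemize}
\end{result}

\begin{result}[Castelnuovo's bound; see \cite{Ra} for positive characteristic]\label{cast}
If a base-point-free series of dimension $s\ge2$ and degree $\delta$ maps $\cX$ birationally onto its image, then $g\le\delta^2/(2s-2)$.
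\end{result}

From now until the end of Section \ref{CC}, we assume that
\begin{equation}\label{hyp}
\text{$\cK$ is a plane arc on no conic,}\quad |\cK|=q+2-t,\quad t\le10^{-4}q^{2/3}.
\end{equation}
Since $t\ge1$, we have $q\ge10^6$ and $t\le10^{-6}q$. Let $\Gamma$ be a component of multiplicity one of the envelope $\cE$, and let $d\le2t$ be its degree. Let $x:\cX\to\Gamma$ be its non-singular model, of genus $g$. Non-singular points of $\Gamma$ are identified with points of $\cX$.

A point of $\Gamma\cap a^*$, where $a\in\cK$, is \emph{regular} if it is a non-singular point of $\cE$. Such a point is $\fq$-rational, and $a^*$ is tangent to $\Gamma$ there with intersection multiplicity $2$. A point $a\in\cK$ is \emph{good} if $a^*$ contains at least $d/4$ regular points. The next lemma follows the arguments of \cite{V2,HK1}.

\begin{lemma}\label{num}
All but at most $8t$ points of $\cK$ are good. The series cut out on $\Gamma$ by lines has orders $0,1,2$. The series cut out by conics has orders $0,1,2,3,4,\nu$, where $\nu>10$ is a power of $p$. Furthermore,
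\begin{equation}\label{e1}
\nu\le2d,\qquad \nu g\ge qd/10,\qquad q/20\le g\le d^2/2,
\end{equation}
\begin{equation}\label{e2}
d^2\ge q/10,\qquad d^3\le8\cdot10^{-12}q^2,\qquad d\le10^{-10}q,\qquad q\ge10^{19}.
\end{equation}
\end{lemma}
\begin{proof}
The sets $\Gamma\cap a^*$ are pairwise disjoint, and each has at least $d/2$ points. At most $d^2/2+d(2t-d)\le2td$ points of $\Gamma$ are singular on $\cE$. This gives the first claim. It also shows that there are at least $d(q-5t)/2>d^2$ regular points. By B\'ezout's theorem, $\Gamma$ coincides with its conjugate over $\fq$, so it is defined over $\fq$.

The existence of a regular point gives $d\ge2$, and by Result \ref{sv}(i) the orders for lines are $0,1,2$. If $d=2$, the good points lie on the dual conic of $\Gamma$, and Lemma \ref{ext} contradicts \eqref{hyp}. So $d\ge3$, and the conics cut out a series of dimension $5$ and degree $2d$. Pairs of lines provide the orders $0,\dots,4$. Let $\nu\le2d$ be the remaining order. Result \ref{sv}(iii) gives
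$$(\nu+10)(2g-2)\ge\tfrac52d(q-5t)-2d(q+5)\ge\tfrac25qd.$$
Since $2g\le d^2$ and $d\le2\cdot10^{-6}q$, we get $\nu>10$, and then $\nu g\ge qd/10$. If $\nu$ were not a power of $p$, then $p\nmid\binom{\nu}{i}$ for some $0<i<\nu$. Both $i$ and $\nu-i$ would be orders, so that $\nu\le8$.

Finally, $g\ge qd/(10\nu)\ge q/20$, whence $d^2\ge q/10$. The bound on $d^3$ comes from $d\le2t$. The last two inequalities in \eqref{e2} follow from the first two.
\end{proof}

Let $\tau:\cX\to\P^2$ be the morphism that sends a general point to its tangent line. Thus $\tau(P)=a$ for every regular point $P\in a^*$. As $p$ is odd and the orders for lines are $0,1,2$, the curve $\Gamma$ is reflexive, and $\tau$ is birational onto the dual curve $\Gamma^*$.

\begin{lemma}\label{dense}
A plane curve of degree $j$ contains at most $16jg/d$ good points.
\end{lemma}
\begin{proof}
The degree $d^*$ of $\Gamma^*$ is at most $2g-2+2d\le4g$. Every good point has multiplicity at least $d/4\ge2$ on $\Gamma^*$. If the given curve does not contain $\Gamma^*$, B\'ezout's theorem gives the bound $4jd^*/d$. If it does, then $j\ge d^*$, and the genus formula for $\Gamma^*$ shows that the total number of good points is at most $4(d^*)^2/d\le4jd^*/d$.
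\end{proof}

The \emph{degree} of a morphism from $\cX$ to a projective space means the degree of the pull-back of a hyperplane.

\begin{lemma}\label{conic}
There is a morphism $W$ from $\cX$ to the projective space of symmetric $3\times3$ matrices, of degree $e$ with $0<e\le60g/\nu$, such that the quadratic forms $Q_P(A)=A^TW(P)^{(\nu)}A$ have the following properties.
\begin{itemize}
\item[\rm(i)] For general $P$, the conic $Q_P=0$ is non-singular.
\item[\rm(ii)] For every $P\in\cX$ we have $Q_P(\tau(P))=0$, and the gradient of $Q_P$ at $\tau(P)$ is a multiple, possibly zero, of $x(P)$.
\end{itemize}
\end{lemma}
\begin{proof}
By Result \ref{sv}(iv), there is a non-zero symmetric matrix $Z$ over $\K(\cX)$ with
\begin{equation}\label{nat}
x^TZ^{(\nu)}x=0.
\end{equation}
At a general point $P$, the conic with matrix $Z(P)^{(\nu)}$ meets $\Gamma$ with multiplicity at least $\nu>4$. It is therefore not a pair of lines, and $\det Z\ne0$.

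Consider the $5\times6$ matrix formed by the Hasse derivatives of orders $0,\dots,4$ of the products $x_ix_j$. It has rank $5$, and differentiation of \eqref{nat} shows that the coefficients in \eqref{nat} span its kernel. So these coefficients are proportional to the maximal minors, which are sections of a line bundle of degree $10(2g-2)+10d$. Thus $Z$ has degree at most $30g/\nu$.

Let $W$ be the adjugate of $Z$. Then $e\le60g/\nu$, and (i) holds. Also $e>0$, since $\Gamma$ is not a conic. By \eqref{nat} and its first derivative, $\tau$ is proportional to $Z^{(\nu)}x$. Hence $W^{(\nu)}\tau\wedge x=0$ and $\tau^TW^{(\nu)}\tau=0$. These identities between morphisms hold at every point, which proves (ii).
\end{proof}

Equation \eqref{nat} is a weak form of the natural embedding used in \cite{KNS}. For a Kestenband arc, the envelope is indeed birational to the Hermitian curve \cite{CK}. In our situation, however, it is not yet known that $\nu^2=q$, or that $Z$ depends on $x$ in any simple way.

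\section{Arcs arising from generators of a threefold}\label{gen}
Let $G(A,X)$ be an irreducible form over $\K$, of degree $k$ in $A$ and degree $m$ in $X$. It defines a threefold $\cZ\subset\P^2\times\P^2$. A pair $(A,B)$ is a \emph{generator} of $\cZ$ if the line $\{A\}\times B^*$ lies on $\cZ$. Let $\sigma$ be a power, with an integer exponent of either sign, of the automorphism $y\mapsto y^p$ of $\K$. We consider the following conditions on $G$ and $\sigma$.
\begin{itemize}
\item[(A)] \emph{$m<d/4$, and $Q_P^\sigma(A)$ divides $G(A,x(P))$ for every $P\in\cX$.}
\item[(B)] \emph{There is an irreducible closed surface $\cS\subset\P^2\times\P^2$ which consists of generators, projects onto both factors, and contains $(a^\sigma,a)$ for every $a$ in a set $\cK'$ of at least $0.9q$ good points.}
\item[(C)] \emph{$k=2$, and the gradient $\nabla_XG$ is not identically zero.}
\end{itemize}
Under (A), the map $P\mapsto(\tau(P)^\sigma,x(P))$ places the curve on $\cZ$. This is what turns good points into generators.

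\begin{lemma}\label{basic}
Assume Condition {\rm(A)}.
\begin{itemize}
\item[\rm(i)] We have $k\ge2$ and $m\ge1$, and $G(A,\cdot)$ is the zero form for only finitely many points $A$.
\item[\rm(ii)] For every good point $a$, the pair $(a^\sigma,a)$ is a generator.
\item[\rm(iii)] There is at most one irreducible closed surface $\cS$ of generators which projects onto the first factor. If it exists, its generators cover $\cZ$.
\end{itemize}
\end{lemma}
\begin{proof}
As $m<d$, the form $G(\cdot,x(P))$ is non-zero for general $P$. Hence $k\ge2$, and $m\ge1$ because the conic $Q_P$ varies with $P$. A curve of points $A$ with $G(A,\cdot)=0$ would give a proper factor of $G$. This proves (i).

By Lemma \ref{conic}(ii), $G(a^\sigma,\cdot)$ vanishes at all regular points of $a^*$. For good $a$ there are more than $m$ of them, and (ii) follows.

For (iii), put
$$\cI=\{(A,B,X)\mid (A,B)\in\cS,\ X\in B^*\}.$$
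This is an irreducible projective threefold. Its image in $\cZ$ contains a line over every $A$, so the image is $\cZ$. Whenever $G(A,\cdot)\neq0$, it follows that all the finitely many generators over $A$ belong to $\cS$. This determines $\cS$.
\end{proof}

In the rest of this section, Conditions (A), (B) and (C) are all assumed. Let $\tilde\cS$ be a desingularisation of $\cS$. Let $H_1$ and $H_2$ be the pull-backs to $\tilde\cS$ of a line of the first and of the second factor. The self-intersection numbers $n_i=H_i^2$ are positive.

\begin{lemma}\label{surf}
The surface $\tilde\cS$ is rational, the pull-back $C$ of a general line of the second factor is isomorphic to $\P^1$, and $H_1\cdot H_2=2$. Moreover $n_1n_2\le4$. For general $A$, the form $G(A,\cdot)$ is a product of $m$ distinct linear factors, and $m\le4$.
\end{lemma}
\begin{proof}
Since $G$ is irreducible, (C) shows that $\nabla_XG$ does not vanish at a general point of $\cZ$. At a point $(A,B,X)$ of $\cI$, this gradient is a multiple of $B$. Hence $\cI\to\cZ$ is birational.

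Compare the fibres over a general point $X$, after replacing $\cS$ by $\tilde\cS$. The fibre of $\cI$ is the divisor $C$ defined by $B\cdot X=0$. The fibre of $\cZ$ is a conic, which is non-singular by (A) and Lemma \ref{conic}(i). So $C$ is reduced and irreducible, and the first projection maps it birationally, hence isomorphically, onto this conic. In particular $H_1\cdot H_2=2$. A general pencil of such curves makes $\tilde\cS$ birational to a conic bundle over $\P^1$, which is rational by Tsen's theorem.

The Hodge index theorem gives $n_1n_2\le4$. For general $A$, the curve $G(A,\cdot)=0$ is reduced by the first sentence of this proof. By Lemma \ref{basic}(iii), it is a union of at most $n_1\le4$ lines.
\end{proof}

\begin{lemma}\label{inv}
The number $q$ is a square $r^2$, and $\sigma$ acts on $\fq$ as $y\mapsto\bar y$. Furthermore, $n_1=n_2$.
\end{lemma}
\begin{proof}
We first show that, for every $(A,B)\in\cS$,
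\begin{equation}\label{grad}
\nabla_AG(A,X)=f(X)\,\Lambda(X)\qquad\text{on the line }B^*,
\end{equation}
where $f$ is a binary form of degree $m-1$ and $\Lambda$ is a triple of linear forms. This is a closed condition, so it suffices to check it at the generic point $(A,B_1)$ of $\cS$. There $G=\prod_{i=1}^m(B_i\cdot X)$. The factors are distinct, so they may be taken over a separable extension of $\K(A_0,A_1,A_2)$, to which the partial derivatives extend. The product rule then gives \eqref{grad} with $f=\prod_{i>1}(B_i\cdot X)$.

The discriminant of $G(\cdot,X)$ has degree $3m\le12$, and it does not vanish on all of $\Gamma$. Since $12d<|\cK'|$, we can choose $a\in\cK'$ such that it vanishes at no regular point of $a^*$. For each regular $P\in a^*$, Condition (A) and Lemma \ref{conic}(ii) then show that $\nabla_AG(a^\sigma,P)$ is a non-zero multiple of $P^\sigma$. By \eqref{grad}, there is a projectivity $\Lambda:a^*\to(a^\sigma)^*$ that agrees with $\sigma$ on all these points.

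Take a coordinate on $a^*$ in which three of the regular points are $0,1,\infty$, and transport it to $(a^\sigma)^*$ by $\sigma$. Then $\Lambda$ becomes the identity. So all regular points of $a^*$ lie in the subline over the fixed field $\mathbb F_{q_0}$ of $\sigma$ in $\fq$. By \eqref{e2},
$$q_0+1\ge d/4\ge\sqrt q/13>q^{1/3}+1.$$
Therefore $q_0=q$ or $q_0^2=q$.

In the Segre embedding, $\cS$ has degree $n_1+4+n_2\le9$. We claim that no other irreducible surface $\cT$ of degree at most $9$ contains all the points $(a^\sigma,a)$, $a\in\cK'$. Indeed, the components of $\cS\cap\cT$ would be points and curves of total degree at most $81$. Then $\cK'$ would lie on a plane curve of degree at most $81$, and Lemma \ref{dense} would give $|\cK'|\le648d<0.9q$.

If $q_0=q$, the claim forces $\cS$ to be the diagonal, contrary to $H_1\cdot H_2=2$. So $q_0=r$. Now $\cT=\{(B^{(r)},A^{(r)})\mid(A,B)\in\cS\}$ contains all the points $(\bar a,a)$, $a\in\cK'$, and its invariants are those of $\cS$ with $n_1$ and $n_2$ interchanged. Hence $\cT=\cS$ and $n_1=n_2$.
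\end{proof}

\begin{proposition}\label{crit}
If Conditions {\rm(A)}, {\rm(B)} and {\rm(C)} hold, then $q$ is a square and $\cK$ is contained in a Kestenband arc.
\end{proposition}
\begin{proof}
By Lemmas \ref{surf} and \ref{inv}, $n_1=n_2\in\{1,2\}$.

Let $n_1=1$. The first projection is birational, so $h^0(H_1)=3$. Restriction to $C$ gives $h^0(H_1+H_2)\le3+4=7$. Hence at least two independent bilinear forms vanish on $\cS$.

Let $n_1=2$. Then $(H_1-H_2)^2=(H_1-H_2)\cdot H_2=0$. By the Hodge index theorem, $H_1$ and $H_2$ are numerically equivalent. They are linearly equivalent because $\tilde\cS$ is rational. Restriction to $C$ gives $h^0(H_2)\le1+3=4$. Thus the linear forms in $A$ and the linear forms in $B$ give two three-dimensional spaces of sections which have a two-dimensional subspace in common. Write a basis of that subspace as $\lambda_i(A)=\mu_i(B)$, $i=1,2$. Then the bilinear form $\lambda_1(A)\mu_2(B)-\lambda_2(A)\mu_1(B)$ has rank $2$ and vanishes on $\cS$.

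In both cases Lemma \ref{herm} applies to $\cK'$, and Lemma \ref{ext} extends the conclusion to $\cK$.
\end{proof}

\section{Conditions (A) and (B)}\label{AB}
In this section $\sigma$ is the automorphism $y\mapsto y^{1/\nu}$. Then $Q_P^\sigma$ is the value at $P$ of the quadratic form $w(A)=A^TWA$, which is irreducible over $\K(\cX)$.

\begin{proposition}\label{propA}
There is an irreducible form $G$ satisfying Condition {\rm(A)} with
\begin{equation}\label{e3}
k\le25d^2/g,\qquad km\le4\cdot10^5d^2/q<d/4,\qquad 6k^2<d.
\end{equation}
\end{proposition}
\begin{proof}
Put $k=\lceil24d^2/g\rceil$ and $m=\lceil ke/d\rceil$. By \eqref{e1} and Lemma \ref{conic}, we have $k\le25d^2/g$ and $m\le1500d/\nu+1\le1502d/\nu$. Since $\nu g\ge qd/10$, it follows that $km\le4\cdot10^5d^2/q$. Since $g\ge q/20$, we also have $6k^2\le1.5\cdot10^6d^4/q^2$. So \eqref{e3} follows from \eqref{e2}.

After a change of coordinates over $\fq$, the coefficient $w_0$ of $A_0^2$ in $w$ is non-zero. For any form $G$ of bidegree $(k,m)$, divide $w_0^kG(A,x)$ by $w$ with respect to the variable $A_0$. The remainder is a form of degree $k$ in $A$, of degree at most one in $A_0$. It has $2k+1$ coefficients, and they depend linearly on $G$. Each of them is homogeneous of degree $k$ in the entries of $W$ and of degree $m$ in $x$. So they are sections of the line bundle
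$$L=x^*\mathcal O(m)\otimes W^*\mathcal O(k),\qquad \deg L=md+ke\le2md.$$
The complete series of $L$ is base-point-free and birational. Result \ref{cast} gives
$$h^0(L)\le2+2m^2d^2/g\le3m^2d^2/g.$$
On the other hand, the space of all forms of bidegree $(k,m)$ has dimension
$$\binom{k+2}{2}\binom{m+2}{2}>6(k+1)\,m^2d^2/g>(2k+1)\,h^0(L).$$
Hence $w$ divides $G(A,x)$ for some $G\ne0$. As $w$ is irreducible, we may replace $G$ by one of its irreducible factors, and this preserves \eqref{e3}. By Gauss's lemma over the local rings of $\cX$, the divisibility holds at every point $P$.
\end{proof}

\begin{proposition}\label{propB}
The form $G$ of Proposition \ref{propA} satisfies Condition {\rm(B)}. The second projection of $\cS$ has degree less than $d$.
\end{proposition}
\begin{proof}
A pair $(A,B)$ is a generator if and only if $G(A,B\times U)$ vanishes identically in $U$. So the set $\cF$ of all generators is cut out by forms of bidegree $(k,m)$. Let $H_1,H_2$ now denote the two line classes on $\P^2\times\P^2$, and measure degrees with $H=kH_1+mH_2$. In the embedding given by $H$, the set $\cF$ is a linear section of a variety of degree $H^4=6k^2m^2$. By the refined B\'ezout theorem \cite[Example 12.3.1]{Fu}, the degrees of all irreducible components $V$ of $\cF$, of whatever dimension, add up to at most $6k^2m^2$.

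By Lemma \ref{basic}(ii), $\cF$ contains $(a^\sigma,a)$ for every good point $a$. We divide its components into three types.

(I) \emph{One of the two projections of $V$ is a point.} Then $V$ contains at most one of the pairs $(a^\sigma,a)$. There are at most $6k^2m^2$ such components.

(II) \emph{$V$ is not of type {\rm(I)}, and its second projection is a curve.} If that curve has degree $j$, then
$$\deg V\ge m\,H_2\cdot H^{\dim V-1}\cdot V\ge mj.$$
So these curves have total degree at most $6k^2m$. By Lemma \ref{dense} and \eqref{e3}, they contain at most $96k^2mg/d\le2400kmd$ good points.

(III) \emph{$V$ is not of type {\rm(I)}, and its second projection is the whole plane.} By Lemma \ref{basic}(i), the first projection of $V$ is generically finite onto its image. Hence $V$ is a surface which projects onto both factors. By Lemma \ref{basic}(iii), there is at most one such component.

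By \eqref{e2} and \eqref{e3}, types (I) and (II) account for at most
$$6k^2m^2+2400kmd\le2402kmd\le10^9d^3/q<q/100$$
good points. There are at least $q+2-9t$ good points in all. So a component $\cS$ of type (III) exists, and it satisfies (B). The degree of its second projection is at most $(\deg\cS)/m^2\le6k^2<d$.
\end{proof}

\section{Condition (C)}\label{CC}
We keep $G$, $\sigma$, $w$ and $\cS$ as in Section \ref{AB}. The first step is to show that the fibres of $\cZ$ over general points of $\Gamma$ contain nothing besides the conics we started from.

\begin{lemma}\label{power}
Over $\K(\cX)$, the form $G(A,x)$ is a non-zero scalar multiple of a power of $w$.
\end{lemma}
\begin{proof}
For $(A,B)\in\cS$, define the \emph{block}
$$T_{A,B}=\{P\in\cX\mid x(P)\in B^*,\ A^TW(P)A=0\}.$$
For each $A$ there is a point $P$ with $A^TW(P)A=0$, because $e>0$. Then $(A,x(P))$ lies on $\cZ$, and hence on a generator belonging to $\cS$. Thus the closed subset of $\cS$ on which the block is non-empty projects onto the first factor. So all blocks are non-empty.

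Fix a general point $B$. The line $B^*$ meets $\Gamma$ in $d$ distinct non-singular points, while there are fewer than $d$ points $A$ with $(A,B)\in\cS$. Let $M$ be the incidence matrix of these $d$ points against the blocks, with one column for each $A$.

The number of blocks through a point is a constructible function on the irreducible surface $\{(B,P)\mid x(P)\in B^*\}$. The number of blocks through two points is a constructible function on a dense open subset of $\cX\times\cX$. Each function is constant outside a subset of dimension at most one. As $B$ is general, every point therefore lies in the same number $\rho>0$ of blocks, and every pair of points in the same number $\lambda$. Hence $MM^T=(\rho-\lambda)I+\lambda J$, where $J$ is the all-one matrix. As in the proof of Fisher's inequality, this real $d\times d$ matrix can be singular only if $\rho=\lambda$. It is singular, so every block consists of all $d$ points.

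For general $A$, every $B$ with $(A,B)\in\cS$ is general. By Lemma \ref{basic}(iii), we conclude that $G(A,x(P))=0$ implies $A^TW(P)A=0$ for general $A$.

Since $m<d$, the form $G(A,x)$ is non-zero. Suppose that it has an irreducible factor other than $w$. This factor defines an irreducible surface in $\P^2\times\cX$ which, by what we have just shown, does not project onto $\P^2$. So it is the product of a plane curve with $\cX$. For every $A$ on that curve, $G(A,\cdot)$ vanishes on $\Gamma$, and hence identically. This contradicts Lemma \ref{basic}(i).
\end{proof}

\begin{proposition}\label{propC}
There are an irreducible form and an automorphism which satisfy Conditions {\rm(A)}, {\rm(B)} and {\rm(C)}.
\end{proposition}
\begin{proof}
We use repeatedly that a form in $X$ of degree less than $d$ which vanishes on $\Gamma$ is zero.

Write $k=2sl$, where $s$ is a power of $p$ and $p\nmid l$. By Lemma \ref{power}, only $s$-th powers of monomials in $A$ occur in $G$. So $G(A,X)=G_1(A^{(s)},X)$, where
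$$G_1=g_0A_0^{2l}+g_1A_0^{2l-1}+g_2A_0^{2l-2}+\cdots$$
is irreducible. Here $g_i$ has degree $i$ in $A_1,A_2$ and degree $m$ in $X$. Scale $w$ so that $w^{(s)}=A_0^2+v_1A_0+v_2$, where $v_1,v_2$ are forms in $A_1,A_2$. On $\Gamma$ we then have $G_1=g_0\,(w^{(s)})^l$ with $g_0\ne0$, whence
$$lv_1=g_1/g_0,\qquad lv_2+\tbinom l2v_1^2=g_2/g_0.$$
It follows that $g_0^2w^{(s)}$ is the restriction of a form $R(A,X)$ of bidegree $(2,2m)$. The equation $R^l=g_0^{2l-1}G_1$ holds on $\Gamma$, and its degree in $X$ is $2ml\le km<d$. So it holds identically. The irreducible form $G_1$ occurs exactly once on the right-hand side, and therefore $l=1$.

Next write $G_1(A,X)=G_2(A,X^{(s')})$, where $s'$ is the largest possible power of $p$. Define $F$ by $F^{(s')}=G_2$. Then $F$ is irreducible and satisfies (C). If $\theta$ is the automorphism $y\mapsto y^{s/s'}$ of $\K$, then
$$G(A,X)=F(A^\theta,X)^{s'}\qquad\text{for all }A,X\in\K^3.$$
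Hence $F(\cdot,x(P))$ is a scalar multiple of $(Q_P^\sigma)^\theta$ for every $P$. Also, $(A,B)\mapsto(A^\theta,B)$ maps $\cS$ onto an irreducible closed surface of generators of $F=0$, which still projects onto both factors. So $F$ and $\theta\sigma$ satisfy (A) and (B) as well.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{mds}}\label{final}
An arc as in Theorem \ref{main} which lies on no conic satisfies \eqref{hyp}. The first assertion of that theorem therefore follows from Propositions \ref{propC} and \ref{crit}, and (ii) is immediate. For $q>10^{25}$ we have $10^{-4}q^{2/3}>\sqrt q+1$, so (i) follows with Result \ref{kest}.

To pass to higher dimensions, we must show that Kestenband arcs do not arise by projection.

\begin{lemma}\label{three}
Let $q=r^2$, and let $\cK$ be an arc of $\PG(3,q)$ with more than $4r+3$ points. There are at most two points of $\cK$ from which the rest of $\cK$ is projected into a Kestenband arc.
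\end{lemma}
\begin{proof}
Suppose that $e_1,e_2,e_3$ are three such points. Take them, with a fourth point $e_0$ of $\cK$, as the coordinate points, and use affine coordinates with $x_0=1$. For $1\le i<j\le3$, the projection of $\cK$ to the $(x_i,x_j)$-plane lies in a Kestenband arc $\cB_{ij}$ through the three coordinate points.

The Hermitian forms which define $\cB_{ij}$ have zero diagonal. Such a form is degenerate if the coefficient of $x_i\bar x_j$ vanishes. So this coefficient maps the two-dimensional $\fr$-space of forms bijectively onto $\fq$. It follows that the affine part of $\cB_{ij}$ is given by a single equation
\begin{equation}\label{bij}
x_i\bar x_j=\alpha_{ij}x_i+\beta_{ij}\bar x_i+\gamma_{ij}x_j+\delta_{ij}\bar x_j.
\end{equation}

Put $u=x_1$. For $j=2,3$, set
$$u_j=u-\delta_{1j},\qquad y_j=\alpha_{1j}u+\beta_{1j}\bar u,\qquad \gamma_j=\gamma_{1j}.$$
The equation of $\cB_{1j}$ reads $u_j\bar x_j-\gamma_jx_j=y_j$. Together with its conjugate, it gives
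$$D_jx_j=E_j,\qquad\text{where}\quad D_j=u_j\bar u_j-\gamma_j\bar\gamma_j,\quad E_j=u_j\bar y_j+\bar\gamma_jy_j.$$
Each $u\in\fq$ with $D_j\ne0$ yields exactly one point $(u,E_j/D_j)$ of $\cB_{1j}$. Since $|\cB_{1j}|<q-1$, we have $\gamma_j\ne0$. So $D_j$ vanishes for exactly $r+1$ values of $u$.

For these values we have $E_j\ne0$. Indeed, the $\fr$-linear map $z\mapsto u_j\bar z-\gamma_jz$ then has rank one, and its image is the kernel of $y\mapsto u_j\bar y+\bar\gamma_jy$. Thus $E_j=0$ would give $r$ collinear points in $\cB_{1j}$.

Write $\alpha,\beta,\gamma,\delta$ for the coefficients in \eqref{bij} when $(i,j)=(2,3)$. Multiplying that equation by $D_2D_3$, we get
\begin{equation}\label{id}
E_2\bar E_3=D_3(\alpha E_2+\beta\bar E_2)+D_2(\gamma E_3+\delta\bar E_3).
\end{equation}
This holds at the $|\cK|-3$ affine points of $\cK$. Their coordinates $u$ are distinct, since a plane through $e_2$ and $e_3$ contains at most one of them. Both sides of \eqref{id} are given by polynomials in $u$ of degree at most $4r$. So \eqref{id} holds for all $u\in\fq$.

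Now let $u$ be any of the $r+1$ zeros of $D_2$. Then $D_3\neq0$, since otherwise \eqref{id} would give $E_2\bar E_3=0$. Also $u_2\bar E_2=\gamma_2E_2$, by the definitions. Therefore \eqref{id} gives
$$E_3/D_3=\bar\alpha+\bar\beta E_2/\bar E_2=\bar\alpha+\bar\beta(u-\delta_{12})/\gamma_2.$$
Thus $\cB_{13}$ contains $r+1$ collinear points, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mds}]
Let the arc $\cK$ have $q+n-t$ points, where $t\le10^{-4}q^{2/3}$. Projection from any $n-2$ of its points gives a plane arc with $q+2-t$ points. Hence $t\ge1$ and $q\ge10^6$, and Theorem \ref{main} applies to every such projection.

We recall the classical projection argument; compare \cite{KM}. Take points $e_0,\dots,e_n$ of $\cK$ as the coordinate points. All coordinates of the remaining points are then non-zero. Suppose that, for each $j\ge2$, the projection to the coordinates $(x_0,x_1,x_j)$ lies on a conic. This conic is irreducible and passes through the three coordinate points. So there are non-zero linear forms $l_0,\dots,l_n$ such that
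$$x_j^{-1}=l_j(x_0^{-1},x_1^{-1}),\qquad j=0,\dots,n,$$
at all the remaining points. No two of these forms are proportional, since otherwise those points would lie in a hyperplane together with $n-1$ coordinate points. Hence $(l_0^{-1}:\dots:l_n^{-1})$ is a normal rational curve containing $\cK$.

Let $n=3$. By Theorem \ref{main} and Lemma \ref{three}, we can choose $e_2$ and $e_3$ so that the projections from both lie on conics. So $\cK$ lies on a twisted cubic, and consequently its projection from each of its points lies on a conic.

Let $n>3$. A projection from $n-2$ points of $\cK$ factors through an arc of $\PG(3,q)$ with $q+3-t$ points. By the case $n=3$, it lies on a conic. The argument above then shows that $\cK$ lies on a normal rational curve.

Finally, if $n\le10^{-4}q^{2/3}+1$, then every arc with at least $q+1$ points satisfies the hypothesis of the theorem. A normal rational curve has exactly $q+1$ points, and the last assertion follows.
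\end{proof}

\end{document}
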